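\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbS}{\mathbb S}
\newcommand{\sR}{\mathsf R}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
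\renewcommand{\Im}{\operatorname{Im}}

\title{The massive scaling limit of the planar random-cluster and six-vertex height functions as $q\searrow4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $q>4$, the critical random-cluster model on the square lattice has a finite correlation length $\xi(q)$, which diverges as $q\searrow4$. We prove that its height function, which is that of the antiferroelectric six-vertex model, has a scaling limit in units of $\xi(q)$. The results are
\begin{enumerate}[nolistsep]
\item Convergence in law, without passing to a subsequence, to a non-Gaussian field which is the same for free and wired boundary conditions,
\item Invariance of this field under all isometries of the plane, and a mass gap, and
\item Asymptotic freedom of its two-point function: the spectral mass above $\mu$ is of exact order $1/\log\mu$, and the total mass is that of the Gaussian free field found at $q=4$.
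\end{enumerate}
The proof continues the commuting transfer matrices to complex spectral parameters, half a period away from the physical one. There, products of boundedly many of them converge, and they approximate translations by a distance of order $\xi(q)$.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

When the correlation length of a lattice model diverges, the model seen at that length should be described by a Euclidean field theory. Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion \cite{DGHMT} proved that the planar random-cluster and Potts models with $q>4$ have a discontinuous phase transition, and computed the correlation length at the transition point. It diverges like $\exp(\pi^2/\sqrt{q-4})$ as $q\searrow4$, so this family of first-order transitions should have a continuum limit. Delfino and Cardy \cite{DC} predicted that the limit is a massive integrable field theory. For the height function, the expected theory is the sine-Gordon model at the marginal coupling $\beta^2=8\pi$, also known as the $SU(2)$ Thirring model \cite{MW,JM}. It should be asymptotically free, with a mass generated by the interaction.

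The side $q\le4$ is now well understood. The transition is continuous \cite{DST}, the six-vertex height function converges to the Gaussian free field \cite{DKLM}, and conformal invariance has been established \cite{ADHLM,OAI}. On the side $q>4$, Manolescu and Mohanarangan \cite{MM} showed that the correlation length becomes isotropic as $q\searrow4$, and D'Alimonte \cite{DA} computed the law of the height at one face, and with it the jumps of the magnetisation and of the energy. Bhattacharya \cite{Bha} recently constructed a marginal sine-Gordon theory from a real-valued lattice field with suitably tuned parameters. To our knowledge, no correlation function of the random-cluster or six-vertex model was known to converge at distances of order $\xi(q)$. We prove the convergence of the whole height field, and establish the main predicted properties of the limit.

\subsection{Results for the random-cluster model}

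Index the faces of the square lattice by $\bbZ^2$. The faces with even sum of coordinates, joined diagonally, form a rotated square lattice. For $q\ge4$, let $\phi^0_q$ and $\phi^1_q$ be the free and wired infinite-volume random-cluster measures on it at $p_c=\sqrt q/(1+\sqrt q)$; see \cite{Gri} for definitions and standard properties. Define $\la\ge0$ by $2\cosh\la=\sqrt q$. By \cite[Theorem~1.2]{DGHMT}, for $q>4$,
\begin{equation}\label{eq:xi}
\de:=\xi(q)^{-1}:=\lim_{n\to\infty}-\tfrac1{2n}\log\phi_q^0[0\longleftrightarrow(0,2n)]
\quad\text{satisfies}\quad \de\sim8e^{-L}\ \text{ as }q\searrow4,\qquad L:=\frac{\pi^2}{2\la}.
\end{equation}
We take $\de$ as the mesh size. Let $\cD_0$ be the space of smooth, compactly supported functions $\vp:\bbR^2\to\bbR$ of zero integral. For $g:\bbZ^2\to\bbR$, set
\[
g^\de(\vp):=\sum_{z\in\bbZ^2}g(z)\int_{\de z+[-\de/2,\de/2]^2}\vp .
\]
Primal and dual clusters are separated by loops, which are almost surely finite. For a loop $\ell$, let $X_\ell(\vp):=(\mathbf 1_{{\rm int}\,\ell})^\de(\vp)$, where ${\rm int}\,\ell$ is the set of faces surrounded by $\ell$. Only finitely many of these numbers are non-zero. Let $(\sigma_\ell)$ be independent fair signs.

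\begin{theorem}\label{thm:RCM}
There is a random distribution modulo constants $\Phi=(\Phi(\vp))_{\vp\in\cD_0}$ such that, for $i\in\{0,1\}$ and $\vp\in\cD_0$, as $q\searrow4$,
\begin{enumerate}[nolistsep,itemsep=2pt]
\item $\sum_\ell\sigma_\ell X_\ell(\vp)$ converges in law under $\phi_q^i$ to $\Phi(\vp)$, so that $\phi^i_q\big[\prod_\ell\cos X_\ell(\vp)\big]\to\bbE[\cos\Phi(\vp)]$;
\item $\phi^i_q\big[\sum_\ell X_\ell(\vp)^2\big]\to\bbE[\Phi(\vp)^2]$.
\end{enumerate}
\end{theorem}

By linearity, the first item holds jointly for finitely many test functions. The second identifies the covariance of $\Phi$ with the limit of the expected number of loops surrounding two points. The next theorem describes the limit.

\begin{theorem}\label{thm:field}
The field $\Phi$ has the following properties.
\begin{enumerate}[nolistsep,itemsep=2pt]
\item It is reflection positive, and its law is invariant under all isometries of $\bbR^2$.
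\item If $F$ and $F'$ are polynomials in the restrictions of $\Phi$ to two half-planes at distance $d$, then
\[|{\rm Cov}(F,F')|\le e^{-d}\,\|F\|_2\|F'\|_2.\]
\item There is a measure $\rho$ on $[1,\infty)$, of total mass $2/\pi$, such that
\begin{equation}\label{eq:KL}
\bbE[\Phi(\vp)^2]=\int\rho(d\mu)\int_{\bbR^2}\frac{|\hat\vp(p)|^2}{|p|^2+\mu^2}\,\frac{dp}{(2\pi)^2}.
\end{equation}
Moreover, for some constant $C$ and all $\mu\ge2$,
\begin{equation}\label{eq:AF}
\frac1{C\log\mu}\le\rho([\mu,\infty))\le\frac C{\log\mu}.
\end{equation}
\item It is not Gaussian.
\end{enumerate}
\end{theorem}

At distance $1/\mu$, the covariance is roughly that of a massless free field multiplied by $\rho([1,\mu])$. By \eqref{eq:AF}, this multiplier approaches its value at $q=4$ only logarithmically. This is the behaviour predicted for an asymptotically free theory; a super-renormalisable interaction would be expected to give a power of $\mu$.

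\begin{remark}
These theorems concern the height field. We do not prove convergence of the loops as curves or of the Potts spin correlations. Nor do we compute the scattering matrix, or identify $\Phi$ with the field of \cite{Bha}.
\end{remark}

\subsection{Results for the six-vertex model}

Consider the six-vertex model with weights $a=b=1$ and $c=2\cosh(\la/2)=\sqrt{2+\sqrt q}$. We view a configuration as the gradient of a height function $h:\bbZ^2\to\bbZ$, with $|h(z)-h(z')|=1$ for adjacent faces. A vertex has weight $c$ if it is a saddle point of $h$, and weight $1$ otherwise. Take an $N\times M$ torus with $N,M$ even, and condition each row to contain as many up arrows as down arrows. Let $\bbP_c$ be the limit as $M\to\infty$ and then $N\to\infty$ (see Proposition~\ref{prop:measure}). Put $\nabla_\alpha h(z):=\frac12(h(z+e_\alpha)-h(z-e_\alpha))$ for $\alpha=1,2$.

\begin{theorem}\label{thm:6V}
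As $c\searrow2$, the following holds under $\bbP_c$.
\begin{enumerate}[nolistsep,itemsep=2pt]
\item For $\vp\in\cD_0$, $h^\de(\vp)$ converges to $\Phi(\vp)$ in law and with all moments.
\item For $k\ge1$ and $\alpha\in\{1,2\}^k$, the function $\de^{-k}\,\bbE_c\big[\prod_{j=1}^k\nabla_{\alpha_j}h(\lfloor z_j/\de\rfloor)\big]$ converges, locally uniformly in points $z_1,\dots,z_k\in\bbR^2$ with distinct second coordinates.
\end{enumerate}
\end{theorem}

The idea of the proof is as follows. The transfer matrix belongs to a commuting family $T_t$ which is $2L$-periodic in $t$, the physical value being $t=L$. An eigenvalue is determined, up to a sign, by its zeros in $t$, which we call particles. The eigenvalues that survive in $T_L^{\,\xi}$ are those whose particles stay at bounded distance from $t=0$. We call this region the \emph{window}. On such eigenvalues, $T_L^{\,\xi}$ is close to a fixed polynomial in the matrices $T_t$ with $t$ in the window. A contour integral expresses $\xi\nabla h$ through the window as well. The scaling limit is thus reduced to products of boundedly many matrices. These converge because their limit is the unique solution of a difference equation. The solution is invariant under translations of $t$, and this symmetry becomes rotational invariance.

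Several ingredients are classical in the physics literature. The fusion of two rows comes from \cite{KRS}, and the use of inversion relations to find eigenvalues from \cite{Str,Bax,KZ}. The difference equation is the reduced quantum Knizhnik--Zamolodchikov equation of \cite{JM}. Its derivation on a finite lattice follows \cite{AK}, and our uniqueness argument is a variant of the analysis of its poles in \cite{BJMST}. That a massive theory can be built from a critical chain with distant spectral parameters is the idea of the light-cone lattice \cite{DdV}. Spectral measures of the height function are central in \cite{DKLM}. We prove all that we need of these tools, starting from the Yang--Baxter equation. The Bethe Ansatz enters only through the free energy and correlation length computed in \cite{DGHMT}.

\subsection{Organization of the paper}

\paragraph{Section 2: Study of the transfer matrices.} This part is analytic, and has four steps.
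\begin{enumerate}[nolistsep]
\item We describe the large eigenvalues for fixed $\la$ and large $N$.
\item We prove that products of matrices in the window converge as $\la\to0$.
\item We show that such products create no particles outside of the window, and deduce that lattice translations converge.
\item We prove that the rescaled gradient of the height function converges as an operator.
\end{enumerate}

\paragraph{Section 3: Proofs of the theorems.} After an a priori bound on $h$, we prove Theorems~\ref{thm:6V}, \ref{thm:RCM} and~\ref{thm:field}, in this order.

\paragraph{Section 4: Matrix computations.} A few explicit identities are verified there.

\paragraph{Notation.} The constant $C$ may change from line to line, and never depends on $\la$ or $N$. We assume that $\la$ is small whenever needed. Subscripts on a matrix indicate the tensor factors on which it acts, and $\sigma^y,\sigma^z$ are Pauli matrices. On $\bbC^2\otimes\bbC^2$, $\sP$ is the swap and $\sP^\pm:=\frac12(1\pm\sP)$.

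\section{Study of the transfer matrices}

\subsection{The monodromy matrix and the large eigenvalues}

Let $\la\in(0,1]$, let $N$ be a multiple of $4$, and write $[x]:=\sinh(\la x)/\sinh\la$. Define
\[
\sR(u):=\begin{pmatrix}[1+u]&&&\\&[u]&1&\\&1&[u]&\\&&&[1+u]\end{pmatrix},\qquad
\kappa(u):=\frac{e^\la}{2\sinh\la}\exp\Big(-\sum_{k\ge1}\frac{e^{-2k\la}\cosh(k\la(2u+1))}{k\cosh(k\la)}\Big).
\]
The function $\kappa$ is analytic for $-2<\Re u<1$. With $a$ an auxiliary copy of $\bbC^2$, set
\[
\sM_a(u):=\kappa(u)^{-N}\,\sR_{aN}(u)\cdots\sR_{a1}(u),\qquad T(u):=\tr_a\sM_a(u),\qquad Z(u):=\tr_a\sigma^z_a\sM_a(u).
\]
The four entries of $\sM$ are operators on $(\bbC^2)^{\otimes N}$. Adding $i\pi/\la$ to $u$ conjugates $\sM_a$ by $\sigma_a^z$, so that $T$ and $Z$ are periodic. The Yang--Baxter equation \cite{Bax} gives
\begin{equation}\label{eq:RTT}
\sR_{ab}(u-v)\sM_a(u)\sM_b(v)=\sM_b(v)\sM_a(u)\sR_{ab}(u-v).
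\end{equation}
Since $\sR_{ab}$ commutes with $\sigma^z_a+\sigma^z_b$, taking traces yields
\begin{equation}\label{eq:comm}
[T(u),T(v)]=0,\qquad[Z(u),T(v)]=[Z(v),T(u)].
\end{equation}
Let $\bbS:=\{-1<\Re u<0\}$ and $\bbS':=\{-\frac54\le\Re u\le\frac14\}$. The following lemma is proved in Section~\ref{sec:comp}.

\begin{lemma}\label{lem:norm}
\begin{enumerate}[label=(\roman*),nolistsep]
\item On the closure of $\bbS$, every entry of $\sM(u)$ has norm at most $1$. The entrywise adjoint of $\sM_a(u)$ is $\sigma_a^y\sM_a(-1-\bar u)\sigma_a^y$.
\item For $|\Re u|<\frac12$, we have $\sM_a(u)\sM_b(u-1)\sP^-_{ab}=\sP^-_{ab}=\sP^-_{ab}\sM_b(u-1)\sM_a(u)$ and
\begin{equation}\label{eq:fusion}
\|\sP^+_{ab}\sM_a(u)\sM_b(u-1)\|+\|\sM_b(u-1)\sM_a(u)\sP^+_{ab}\|\le C|\tan(\pi u/2)|^N .
\end{equation}
\end{enumerate}
\end{lemma}

Take traces in (ii) against $1$, and against $\sigma_a^z+\sigma_b^z$, which is annihilated by $\sP^-_{ab}$. The operators
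\begin{equation}\label{eq:inv}
T(u)T(u-1)-1,\qquad Z(u)T(u-1)+T(u)Z(u-1),\qquad Z(u-1)T(u)+T(u-1)Z(u)
\end{equation}
then have norm at most $C|\tan(\pi u/2)|^N$.

\paragraph{Relation with the six-vertex model.} The matrix $\sigma_a^z\sR_{aj}(u)\sigma_j^z$ is $\sR_{aj}(u)$ with $[u]$ replaced by $-[u]$, and $\sR_{aj}$ commutes with $\sigma_a^z\sigma_j^z$. Hence, on the balanced subspace $\{\sum_j\sigma_j^z=0\}$, conjugation by $\Sigma:=\prod_{j\text{ even}}\sigma_j^z$ makes this replacement in $T(u)$ and $Z(u)$. Now $1/[\frac12]=c$, and we check in Section~\ref{sec:comp} that
\[
\log\frac{\kappa(-1/2)}{[1/2]}=\mathfrak f:=\frac\la2+\sum_{k\ge1}\frac{e^{-k\la}\tanh(k\la)}k .
\]
Up to conjugation by $\Sigma$, the operator $V:=T(-\frac12)$ is therefore $e^{-N\mathfrak f}$ times the six-vertex transfer matrix. The operator $Z(-\frac12)$ is the same matrix, weighted by the vertical increment of $h$ between columns $N$ and $1$. Also, $U:=T(0)$ is the horizontal translation, $Z(0)=\sigma_1^zU=U\sigma_N^z$, and $\sigma^z_j$ is the horizontal increment of $h$ across column $j$.

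Let $\Lambda_0(N)$ be the Perron--Frobenius eigenvalue of the balanced block, and let $\Om$ be the image under $\Sigma$ of the corresponding unit vector. By \cite[Theorem~1.3]{DGHMT}, $\frac1N\log\Lambda_0(N)\to\mathfrak f$.

\paragraph{Eigenvalues.} It is convenient to use also the variable $t$ given by
\[
u=-\tfrac12+\tfrac i\pi(t-L),
\]
and to write $\sM_t,T_t,Z_t$ in this variable. Then $\bbS$ is $\{|\Im t|<\frac\pi2\}$ and $\bbS'$ is $\{|\Im t|\le\frac{3\pi}4\}$. The period is $2L$, the point $u-1$ corresponds to $t+i\pi$, and
\[
V=T_L,\qquad U=T_{L-i\pi/2},\qquad T_t^*=T_{\bar t},\qquad Z_t^*=-Z_{\bar t}.
\]
The $T_t$ have a common orthonormal eigenbasis containing $\Om$. An \emph{eigenvalue} is thus an analytic function $f(t)$, real on $\bbR$ and bounded by $2$ on $\bbS$. Let $\mathcal B_\la$ be the set of functions
\begin{equation}\label{eq:B}
\pm\prod_{j=1}^n\prod_{k\ge0}\tanh\frac{t-t_j+2kL}2\,\tanh\frac{t_j-t+2(k+1)L}2,\qquad n\ge0\text{ even},\quad t_j\in[-L,L).
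\end{equation}

\begin{lemma}\label{lem:eigen}
Fix $\la$ and $\ep>0$. For $N$ large, every eigenvalue with $|f(L)|\ge\frac12$ is within $\ep$ of an element of $\mathcal B_\la$, uniformly on $\bbS'$. The eigenvalue $f_\Om$ of $\Om$ is within $\ep$ of $1$ on $\bbS'$.
\end{lemma}

\begin{proof}
Let $f_N$ be such eigenvalues, with $N\to\infty$. Along a subsequence they converge on $\bbS$ to some $f\not\equiv0$. We use the variable $u$ for a moment. By \eqref{eq:inv}, $f_N(u)f_N(u-1)\to1$ locally uniformly on $\{|\Re u|<\frac12\}$. By Hurwitz's theorem, $f$ can only vanish on $\Re u=-\frac12$. The same relation and periodicity then bound $f_N$ on the lines $\Re u=s$ and $\Re u=-1-s$, for $0<s<\frac12$. By the maximum principle and Vitali's theorem, the convergence extends to $-\frac32<\Re u<\frac12$, and $f(u)f(u-1)=1$. As $\overline{f(u)}=f(-1-\bar u)$, we get $|f|=1$ on $\partial\bbS$.

For each $j$, the product over $k$ in \eqref{eq:B} is $2L$-antiperiodic, has modulus $1$ on $\partial\bbS$, and vanishes in $\bbS$ only on $t_j+2L\bbZ$. Divide $f$ by one such factor for each of its zeros in a period. The quotient has no zeros and has modulus $1$ on $\partial\bbS$, so it is a real constant of modulus $1$. Periodicity forces $n$ to be even. Thus $f\in\mathcal B_\la$, which proves the first claim.

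The only $f\in\mathcal B_\la$ with $f(L)\ge1$ is $1$. For the second claim it therefore suffices to show that $\Lambda_0(N)\ge e^{N\mathfrak f}$. Let $\mathcal Z^{(r)}$ be the weight of the configurations of the $N\times M$ torus with $N/2+r$ up arrows per row. Using the column-to-column transfer matrix,
\[
\sum_r\mathcal Z^{(r)}e^{2ir\theta}=\tr\big[(e^{i\theta}A+e^{-i\theta}A^{\sf T})^N\big]\ge0,
\]
where $A$ is the part of that matrix in which a marked vertical arrow points up. The constant coefficient of a non-negative trigonometric polynomial is the largest one. Hence $(N+1)\mathcal Z^{(0)}\ge\sum_r\mathcal Z^{(r)}\ge\Lambda_0(M)^N$. Take $M$-th roots and let $M\to\infty$ along multiples of $4$.
\end{proof}

From now on we set $\ep:=e^{-1/\de}$, and choose $N=N(\la)$ so large that
\begin{itemize}[nolistsep]
\item the conclusion of Lemma~\ref{lem:eigen} holds;
\item the norms in \eqref{eq:fusion} and \eqref{eq:inv} are at most $\ep$ for all $|\Re u|\le\frac14$ (by periodicity, a compact set of $u$ suffices);
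\item in a box of side $\de^{-2}$, the measure on the infinite cylinder of circumference $N$ is within $\ep$ of $\bbP_c$ in total variation.
\end{itemize}
Only the parameter $\la$ remains, and limits are taken as $\la\to0$.

\subsection{Convergence in the window}

Let $\mathcal V$ be the span of the eigenvectors whose eigenvalue is within $\ep$ of $1$ on $\bbS'$. It contains $\Om$.

\begin{proposition}\label{prop:qKZ}
There are analytic functions $D_n:\bbS^n\to{\rm End}((\bbC^2)^{\otimes n})$ such that, for any unit vectors $\psi_\la\in\mathcal V$ and any real numbers $\vartheta_\la$,
\[
\big\langle\psi_\la,\sM_1(u_1+i\vartheta_\la)\cdots\sM_n(u_n+i\vartheta_\la)\,\psi_\la\big\rangle\longrightarrow D_n(u_1,\dots,u_n),
\]
where $1,\dots,n$ label auxiliary spaces. In particular, $D_n$ is invariant under a common imaginary translation of its variables.
\end{proposition}

\begin{proof}
We drop $\vartheta_\la$ from the notation, since all the bounds used are uniform in it. By Lemma~\ref{lem:norm}(i) and Montel's theorem, subsequential limits $(D_n)_{n\ge0}$ exist and are bounded. We derive equations for them, and show that these have a single solution. Note that $\sR(w)\to\mathsf r(w):=w+\sP$.

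\medskip\noindent{\bf Step 1: The equations.} Fix $u_1,\dots,u_{n-1}\in\bbS$, and set
\[
\mathbf X:=\sM_1(u_1)\cdots\sM_{n-1}(u_{n-1}),\qquad \mathbf R_b(v):=\sR_{b,n-1}(v-u_{n-1})\cdots\sR_{b,1}(v-u_1).
\]
By \eqref{eq:RTT},
\begin{equation}\label{eq:pull}
T(v)\,\mathbf X=\tr_b\big[\mathbf R_b(v)^{-1}\,\mathbf X\,\sM_b(v)\,\mathbf R_b(v)\big].
\end{equation}
Any $Y_{ab}$ with $Y=Y\sP^-_{ab}$ has the form $E_b\sP^-_{ab}$, and then $E=2\tr_aY$. With \eqref{eq:fusion}, this fact and its transpose give, for $|\Re u|\le\frac14$,
\[
\sM_b(u-1)\sM_a(u)=2\sM_b(u-1)T(u)\sP^-_{ab}+O(\ep),\qquad \sM_b(u)\sM_a(u-1)=2\sP^-_{ab}\sM_b(u)T(u-1)+O(\ep).
\]
Let $\mathbf D_a(u)$ be the compression of $\mathbf X\,\sM_a(u)$ to $\mathcal V$. Multiplying \eqref{eq:pull} on the right by $\sM_a$, we find
\begin{align*}
T(u-1)\,\mathbf D_a(u)&=2\tr_b\big[\mathbf R_b(u-1)^{-1}\mathbf D_b(u-1)\sP^-_{ab}\mathbf R_b(u-1)\big]\,T(u)+O(\ep),\\
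T(u)\,\mathbf D_a(u-1)&=2\tr_b\big[\mathbf R_b(u)^{-1}\sP^-_{ab}\mathbf D_b(u)\mathbf R_b(u)\big]\,T(u-1)+O(\ep),
\end{align*}
locally uniformly away from the poles of $\mathbf R_b(v)^{-1}$, which are at $v=u_j\pm1$. On $\mathcal V$ we have $T=1+O(\ep)$. The first line thus bounds $\mathbf D(u)$ for $0\le\Re u\le\frac14$, and the second bounds it for $-\frac54\le\Re u\le-1$. The convergence in the last variable therefore extends to the interior of $\bbS'$. Write $D_a(u):=D_n(u_1,\dots,u_{n-1},u)$, with $a$ the label of the last space, and let $\mathbf r_b$ be the limit of $\mathbf R_b$. Then
\begin{align}
D_a(u)&=2\tr_b\big[\mathbf r_b(u-1)^{-1}D_b(u-1)\,\sP^-_{ab}\,\mathbf r_b(u-1)\big],\label{eq:E1}\\
D_a(u-1)&=2\tr_b\big[\mathbf r_b(u)^{-1}\,\sP^-_{ab}\,D_b(u)\,\mathbf r_b(u)\big].\label{eq:E2}
\end{align}
These equations continue $D_n$ meromorphically to $u\in\bbC$. The continuation is jointly analytic for $-2<\Re u<1$. We record three more properties.
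\begin{enumerate}[label=(\alph*),nolistsep]
\item $\tr_nD_n=D_{n-1}$.
\item By \eqref{eq:RTT}, exchanging $u_j$ and $u_{j+1}$ together with their spaces conjugates $D_n$ by $\mathsf r(u_j-u_{j+1})$. This matrix is invertible for $u_j,u_{j+1}\in\bbS$.
\item For $v\in\bbS$, both $\sP^-_{n-1,n}D_n(\dots,v,v+1)$ and $D_n(\dots,v,v-1)\sP^-_{n-1,n}$ equal $D_{n-2}\,\sP^-_{n-1,n}$. This is Lemma~\ref{lem:norm}(ii) when $v\pm1$ is interior to $\bbS'$, and extends analytically in $v$.
\end{enumerate}

\medskip\noindent{\bf Step 2: Uniqueness.} Consider two families, bounded on the sets $\bbS^n$, with all these properties, and assume that they agree up to order $n-1$. Fix $u_1,\dots,u_{n-1}\in\bbS$ with distinct imaginary parts. Let $\Delta(u)$ be the difference of the two functions of order $n$.

We claim that $\Delta$ is entire. Since $\mathsf r(w)^{-1}=\sP^+/(w+1)+\sP^-/(w-1)$, the continuation can only create poles at the points $u_j\pm2$; any other pole would be inherited from one of these. Take $j=n-1$. In \eqref{eq:E1}, the factor $\mathsf r_{bj}(v-u_j)^{-1}\Delta_b(v)$ is regular at $v=u_j+1$, because $\sP^-_{bj}\Delta_b(u_j+1)=0$ by (c). In \eqref{eq:E2}, the simple pole at $u=u_j-1$ is multiplied by $\Delta_b(u_j-1)\mathsf r_{bj}(-1)=-2\Delta_b(u_j-1)\sP^-_{bj}=0$. So $\Delta$ is regular at $u_{n-1}\pm2$, and by (b) at every $u_j\pm2$.

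By (a), $\tr_b\Delta_b=0$. Therefore $2\tr_b[\Delta_b\sP^-_{ab}]=2\tr_b[\sP^-_{ab}\Delta_b]=-\Delta_a$. Since $u^{1-n}\mathbf r_b(u)=1+O(1/|u|)$, equations \eqref{eq:E1} and \eqref{eq:E2} give, for $|u|$ large,
\[
\|\Delta(u)+\Delta(u-1)\|\le\frac C{|u|}\min\big\{\|\Delta(u)\|,\|\Delta(u-1)\|\big\}.
\]
As $\Delta$ is bounded on $\bbS$, iteration shows that it has polynomial growth. It is thus a polynomial, and being bounded on $\bbS$ it is constant. The last display forces the constant to be $0$. Induction on $n$ concludes the proof.
\end{proof}

The properties used in Step 2 are preserved by conjugation by $g^{\otimes n}$ with $g\in SU(2)$. Hence $D_2(u,u+w)=\frac14(1-G(w))+\frac12G(w)\sP$ for a function $G$, analytic for $|\Re w|<1$. We check in Section~\ref{sec:comp} that \eqref{eq:E1} then reads
\begin{equation}\label{eq:G}
(w^2-1)\,G(w+1)+w(w+2)\,G(w)=1.
\end{equation}

\paragraph{The limiting Hilbert space.} Let $\mathcal A$ be the $*$-algebra of formal polynomials in the entries of the $\sM_t$, $|\Im t|<\frac\pi2$. For $X\in\mathcal A$, let $X_\la$ be the corresponding matrix. Proposition~\ref{prop:qKZ} with $\vartheta_\la=-L/\pi$ shows that $W(X):=\lim\langle\Om,X_\la\Om\rangle$ exists. The GNS construction for the state $W$ provides a Hilbert space $\cH$, a cyclic vector and bounded operators analytic in $t$. We keep the names $\Om,\sM_t,T_t,Z_t$ for them. Translation invariance of the $D_n$ provides unitaries $(\mathcal U_\tau)_{\tau\in\bbR}$ with
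\[
\mathcal U_\tau\Om=\Om,\qquad\mathcal U_\tau\sM_t\,\mathcal U_\tau^*=\sM_{t+\tau}.
\]
We say that vectors $\psi_\la$ \emph{converge} to $\psi\in\cH$ if $\|\psi_\la-X_\la\Om\|\to\|\psi-X\Om\|$ for all $X\in\mathcal A$. Every $\psi\in\cH$ is such a limit, and scalar products pass to the limit. Uniformly bounded matrices $B_\la$ \emph{converge} to an operator $B$ if $B_\la\psi_\la\to B\psi$ whenever $\psi_\la\to\psi$. It is enough to check this for $\psi_\la=X_\la\Om$. Clearly $X_\la\to X$, and convergence is preserved by sums, products and uniform approximation in norm.

\subsection{Particles and translations}

The next lemma says that operators in the window almost commute with distant transfer matrices. The decay is slow, but it is square integrable.

\begin{lemma}\label{lem:tight}
Let $X$ be a product of $k$ entries of $\sM_{t_1},\dots,\sM_{t_k}$. Let $t\in[-L,L]$ satisfy $|t-t_j|\ge C_0$ for all $j$, where $C_0$ is an absolute constant. For $\la$ small, $[T_t,X_\la]$ is a linear combination of products of $k+1$ entries of $\sM_{t_1},\dots,\sM_{t_k},\sM_t$, with coefficients at most $C_k\sum_j|t-t_j|^{-1}$. The same holds in $\cH$, for $t\in\bbR$.
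\end{lemma}

\begin{proof}
Put $w:=i(t-t_j)/\pi$. For $\la$ small, $\la|\Im w|\le3\pi/4$, so that $|[w]|\ge|\sin(\la\Im w)|/\sinh\la\ge|w|/C$. Moreover $[1+w]/[w]=\cosh\la+\cosh(\la w)/[w]$. Thus $\sR(w)/[w]=1+O(1/|w|)$. Insert this in \eqref{eq:pull}. The coefficients converge as $\la\to0$, which gives the statement in $\cH$.
\end{proof}

In particular, $\|(1-T_t)X_\la\Om\|\le C_X/(1+|t|)$ for $X\in\mathcal A$ and $|t|\le L$. Call an eigenvalue \emph{$R$-good} if $f(t)\ge\frac12$ for $R\le|t|\le L$. By Cauchy's estimate, eigenvalues are uniformly Lipschitz on $\bbR$. One that is not $R$-good thus satisfies $\int_{R\le|t|\le L}(1-f)^2\ge1/C$, and
\begin{equation}\label{eq:tight}
\|\mathbf 1_{\{f\text{ is not $R$-good}\}}\,X_\la\Om\|^2\le C_X/R .
\end{equation}
Let $\cG$ be the set of functions
\[
f(t)=\prod_{j=1}^n\tanh\frac{t-t_j}2,\qquad n\ge0\text{ even},\quad t_j\in\bbR,
\]
and define on $\cG$
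\[
P_\pm:=\frac14\sum_je^{\pm t_j},\qquad H:=P_++P_-,\qquad\mu:=2\sqrt{P_+P_-}.
\]
Note that $H\ge\mu\ge n/2$. Let $\cG_R$ be the set of $f\in\cG$ with $f\ge\frac12$ outside $(-R,R)$. Its elements satisfy $\tanh(R)^n\ge\frac12$. So $\cG_R$ is compact for locally uniform convergence on $\bbS$, and $P_\pm$ are continuous on it.

In the same way, the approximation \eqref{eq:B} of an $R$-good eigenvalue has sign $+$ and boundedly many zeros $t_j$, all in $[-R,R]$. Any family $f_\la$ of $R$-good eigenvalues therefore converges along a subsequence to some $f\in\cG_R$. Expanding \eqref{eq:B} and using \eqref{eq:xi}, we obtain along this subsequence
\begin{equation}\label{eq:disp}
\log f_\la(L+s)=-\de\,\big(e^{-s}P_+(f)+e^sP_-(f)\big)+o(\de),\qquad s\in\{0,-\tfrac{i\pi}2\}.
\end{equation}

\begin{proposition}\label{prop:calc}
\begin{enumerate}[label=(\roman*),nolistsep]
\item The joint spectral measure of the $T_t$ on $\cH$ is carried by $\cG$.
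\item Let $F_\la$ be uniformly bounded functions of the eigenvalue, and let $F:\cG\to\bbC$ be bounded and continuous on each $\cG_R$. Assume that $F_\la(f_\la)\to F(f)$ whenever $R$-good eigenvalues $f_\la$ converge to $f$ along a subsequence, for any $R$. Then $F_\la(T)\to F(T)$.
\item The eigenspace of $f\equiv1$ is $\bbC\Om$. Hence $H\ge1$ on $\Om^\perp$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal X$ be the compact space of analytic functions on $\bbS$ that are real on $\bbR$ and bounded by $2$. Polynomials in the values $f(t)$ are dense in $C(\mathcal X)$. Hence, for $X\in\mathcal A$, the spectral measure of $X_\la\Om$ converges weakly to that of $X\Om$. By \eqref{eq:tight} and the discussion above, the latter gives mass at most $C_X/R$ to $\mathcal X\setminus\cG_R$. This proves (i).

Fix $R$ and $\eta>0$. Choose a polynomial $Q$ which is within $\eta$ of $F$ on $\cG_R$, and bounded by $\sup|F|+1$ on $\mathcal X$. For $\la$ small, $Q$ is within $2\eta$ of $F_\la$ on $R$-good eigenvalues. So $\|(F_\la-Q)(T)X_\la\Om\|$ and $\|(F-Q)(T)X\Om\|$ are both $O(\eta+R^{-1/2})$. As $Q(T)X\in\mathcal A$, (ii) follows.

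By (ii), the projection on $\mathcal V$ converges to the projection $\Pi$ on the eigenspace of $f\equiv1$. A unit vector $\psi$ of this eigenspace is thus a limit of unit vectors of $\mathcal V$, and Proposition~\ref{prop:qKZ} gives $\langle\psi,X\psi\rangle=W(X)$. Hence $\Pi X\Pi=W(X)\Pi$, and $\Pi X\Om\in\bbC\Om$ for all $X\in\mathcal A$.
\end{proof}

We regard $P_\pm$ and $H$ as self-adjoint operators on $\cH$. They satisfy $\mathcal U_\tau P_\pm\mathcal U_\tau^*=e^{\mp\tau}P_\pm$. For $z=(x,y)$ with $y>0$, put
\[
\mathcal T(z):=\exp\big(-(y+ix)P_+-(y-ix)P_-\big).
\]
By \eqref{eq:disp} and Proposition~\ref{prop:calc}, $U^xV^y\to\mathcal T(z)$ whenever $\de\cdot(x,y)\to z$.

\subsection{The gradient of the height function}

Define $K_t:=\frac12(T_t^{-1}Z_t+Z_tT_t^{-1})$, with $T_t^{-1}:=0$ on the kernel of $T_t$. Between positive powers of $V$, the observables $\nabla_1h$ and $\nabla_2h$ are represented by
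\[
K^{(1)}:=K_{L-i\pi/2}=\tfrac12(\sigma^z_N+\sigma^z_1),\qquad K^{(2)}:=K_L .
\]
Between vectors of $\cH$ with bounded spectral support for $H$, define for $r$ large
\begin{equation}\label{eq:J}
J_\pm:=\frac1{8\pi i}\int_{\pm r-i\pi/2}^{\pm r+i\pi/2}e^{\pm t}K_t\,dt,\qquad J_1:=i(J_+-J_-),\qquad J_2:=J_++J_- .
\end{equation}

\begin{proposition}\label{prop:current}
The forms $J_\pm$ do not depend on $r$, for $r$ large. For every $\eta>0$ and $\alpha\in\{1,2\}$, the operator $e^{-\eta H}J_\alpha e^{-\eta H}$ is bounded, and
\[
\de^{-1}\,|V|^{\eta/\de}K^{(\alpha)}|V|^{\eta/\de}\longrightarrow e^{-\eta H}J_\alpha e^{-\eta H}.
\]
\end{proposition}

\begin{proof}
Call $e(f):=-\de^{-1}\log|f(L)|$ the energy of an eigenvalue. By Lemma~\ref{lem:eigen}, $\|V\|\le1+\ep$. Let $\Pi_E$ be the projection on $\{e\le E\}$.

\medskip\noindent{\bf Step 1: A contour integral.} Let $1\le E\le\de^{-1/2}$ and $\log(200E)\le r\le L-1$. An eigenvalue with $e(f)\le E$ is within $\ep$ of a function \eqref{eq:B}. Since $-\log\tanh(x/2)\ge2e^{-x}$, its zeros satisfy $\sum_je^{\pm t_j}\le8E$. It follows from \eqref{eq:B} that $\frac12\le|f|\le2$ on the rectangle
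\[
\mathcal R:=\{r\le\Re t\le2L-r,\ |\Im t|\le\tfrac{3\pi}4\}.
\]
In this step, all operators are compressed to the range of $\Pi_E$. Then $K_t$ is analytic on $\mathcal R$, and has norm at most $4$ for $|\Im t|\le\frac\pi2$. Multiply the last two operators in \eqref{eq:inv} on the left and on the right by the inverses of the transfer matrices. This gives
\begin{equation}\label{eq:anti}
K_t+K_{t+i\pi}=O(\ep)\qquad\text{when }t,\,t+i\pi\in\mathcal R .
\end{equation}
In particular, $K_t$ is bounded on all of $\mathcal R$.

Let $s\in\{0,-\frac{i\pi}2\}$. Integrate $K_t/\sinh(t-L-s)$ along the boundary of $\mathcal R\cap\{\Im t\le\frac\pi4\}$. The only pole inside is $L+s$, and the horizontal sides cancel up to $O(\ep)$ by \eqref{eq:anti}. Up to $O(e^{3r-3L})$, the kernel equals $-2e^{t-L-s}$ on the left side and $2e^{L+s-t}$ on the right side. Move the right side to $\Re t=-r$ by periodicity, and recentre both sides using \eqref{eq:anti}. We obtain
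\begin{equation}\label{eq:cauchy}
K_{L+s}=8e^{-L}\big(e^{-s}J_{+,\la}+e^sJ_{-,\la}\big)+O(e^{3r-3L}),
\end{equation}
where $J_{\pm,\la}$ are the matrices given by formula \eqref{eq:J}. The choice $r=\log(200E)$ yields
\begin{equation}\label{eq:energy}
\|\Pi_EK^{(\alpha)}\Pi_E\|\le C\de E .
\end{equation}

\medskip\noindent{\bf Step 2: Bounded energies.} Fix $E\ge1$ and $r\ge\log(200E)$. Let $\chi:\bbR\to[0,1]$ be continuous, equal to $1$ below $E/2$ and to $0$ above $E$. For $t\in\bbS$ with $\Re t=\pm r$, \eqref{eq:disp} and Proposition~\ref{prop:calc} give $\chi(e)\to\chi(H)$ and $\chi(e)T_t^{-1}\to\chi(H)T_t^{-1}$. Hence $\chi(e)K_t\chi(e)\to\chi(H)K_t\chi(H)$. By \eqref{eq:cauchy}, \eqref{eq:xi} and dominated convergence,
\[
\de^{-1}\chi(e)K^{(\alpha)}\chi(e)\longrightarrow\chi(H)J_\alpha\chi(H).
\]
The left-hand side does not involve $r$, so neither does the right-hand side.

\medskip\noindent{\bf Step 3: Large energies.} Let $A:=\de^{-1}|V|^{\eta/\de}K^{(\alpha)}|V|^{\eta/\de}$. For $1\le E\le\frac12\de^{-1/2}$, \eqref{eq:energy} gives
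\[
\|\Pi_{2E}A\Pi_{2E}-\Pi_EA\Pi_E\|\le CEe^{-\eta E}.
\]
For $E\ge\frac12\de^{-1/2}$, the trivial bound $\|VK^{(\alpha)}V\|\le C$ gives $\|A-\Pi_EA\Pi_E\|\le C\de^{-1}e^{-\eta E/2}$, which tends to $0$ with $\la$. Sum over dyadic scales. We find that $A$ is uniformly bounded, and that $\limsup_\la\|A-\chi(e)A\chi(e)\|\to0$ as $E\to\infty$. Since $|V|^{\eta/\de}\to e^{-\eta H}$, Step 2 concludes the proof.
\end{proof}

It follows that $J_1$ is symmetric and $J_2$ is antisymmetric. Independence of $r$ also gives
\begin{equation}\label{eq:boost}
\mathcal U_\tau J_\pm\,\mathcal U_\tau^*=e^{\mp\tau}J_\pm .
\end{equation}

\section{Proofs of the theorems}

\subsection{The infinite-volume measure}

We first identify $\bbP_c$ through the correspondence of Baxter, Kelland and Wu \cite{BKW}. Statements of this kind are well known, see for instance \cite{GP}. We give a proof because we need two families of tori. The \emph{tilted torus} has faces $\bbZ^2/\langle(n,n),(n,-n)\rangle$; on it, we condition the height function to be single-valued.

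\begin{proposition}\label{prop:measure}
Let $q\ge4$. Sample a configuration from $\frac12(\phi_q^0+\phi_q^1)$, and give its loops independent signs $\tilde\sigma_\ell$, equal to $\pm1$ with probability $e^{\pm\la}/\sqrt q$. Let $h$ increase by $\tilde\sigma_\ell$ upon entering $\ell$. The gradient of $h$ is the local limit of the six-vertex model on balanced $N\times M$ tori as $N,M\to\infty$, and on tilted tori as $n\to\infty$. Moreover, $\bbP_c\to\bbP_2$ locally as $c\searrow2$.
\end{proposition}

\begin{proof}
Split each six-vertex configuration into oriented loops as in \cite[Section~3.3]{DGHMT}. A contractible loop has weight $e^{\pm\la}$ according to its orientation, and a non-contractible loop has weight $1$. An unoriented configuration with $\ell_c$ contractible and $\ell_0$ non-contractible loops thus has weight $\sqrt q^{\,\ell_c}g$. Here $g$ is $2^{\ell_0}$ or $\binom{\ell_0}{\ell_0/2}$, depending on the common homotopy class of the non-contractible loops. Changing one edge affects at most two loops, and so changes the weight by a bounded factor. Any local limit therefore has finite energy. It is also translation invariant, so it has at most one infinite cluster \cite{BK}.

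Fix a finite set $F$ of edges. Under the limit, there is almost surely a box $B$ such that at most one cluster of $B\setminus F$ joins $F$ to $\partial B$. On this event, changing edges of $F$ on the torus only creates or absorbs contractible loops. The conditional law on $F$ is then the critical random-cluster measure with the induced boundary conditions. The limit is thus a Gibbs measure, and every such measure is a convex combination of $\phi^0_q$ and $\phi^1_q$ \cite{GM}. Translation by $e_1$ followed by duality preserves the limit and exchanges these two measures, so the combination is $\frac12(\phi^0_q+\phi^1_q)$. All its loops are finite, and their orientations pass to the limit.

Finally, $\phi^0_4=\phi^1_4$ \cite{DST}. Comparison with free and wired measures in a large box shows that $\phi^0_q$ and $\phi_q^1$ both tend to this measure as $q\searrow4$.
\end{proof}

In particular, $\bbP_c$ is invariant under the symmetries of $\bbZ^2$ and under $h\mapsto-h$. The next bound is an instance of Gaussian domination, as introduced in \cite{FSS}.

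\begin{lemma}\label{lem:GD}
For $c\ge2$ and finitely supported $g:\bbZ^2\to\bbR^2$, we have
\[\bbE_c\Big[\exp\sum_zg(z)\cdot\nabla h(z)\Big]\le\exp\Big(C\sum_z|g(z)|^2\Big).\]
\end{lemma}

\begin{proof}
We work on a tilted torus. Each vertex is crossed by two diagonals $d$, which join opposite faces. The difference $\nabla_dh$ is $\pm2$ for exactly one of them if the vertex has weight $1$, and all other such differences vanish. With $\gamma:=\frac14\log c$, the partition function is therefore proportional to $\mathcal Z(0)$, where
\[
\mathcal Z(b):=\sum_h\exp\Big(-\gamma\sum_d(\nabla_dh-b_d)^2\Big)
\]
and the sum is over height functions modulo constants.

Cut the torus into two mirror halves along two opposite diagonal lines of faces. Given $h$ on these lines, the halves interact only through the diagonals joining a face to its mirror image. Write the corresponding Gaussian factors as Fourier integrals and apply the Cauchy--Schwarz inequality. This gives $\mathcal Z(b)^2\le\mathcal Z(b^+)\mathcal Z(b^-)$. Here $b^\pm$ vanishes on the crossing diagonals, equals $b$ on the lines and on one half, and is extended to the other half by reflection.

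Among the maximisers of $\mathcal Z$, take $b$ with the fewest non-zero entries. If some $b_d\ne0$, cut across $d$. Then $b^+$ and $b^-$ are maximisers, and one of them has fewer non-zero entries. Hence $b=0$. The inequality $\mathcal Z(b)\le\mathcal Z(0)$ reads $\bbE\exp(2\gamma\sum b_d\nabla_dh)\le\exp(\gamma\sum b_d^2)$. Let $n\to\infty$, and note that $2\nabla_\alpha h(z)$ is a sum of two diagonal differences.
\end{proof}

Every $\vp\in\cD_0$ is the divergence of a smooth compactly supported field $\psi$. The infimum of $\|\psi\|_{L^2}$ over such fields is $\|\vp\|_{-1}:=(\int|\hat\vp(p)|^2|p|^{-2}dp/(2\pi)^2)^{1/2}$. Since $h$ is Lipschitz, Taylor's formula and summation by parts give
\begin{equation}\label{eq:parts}
h^\de(\dv\psi)=-\de\sum_z\psi(\de z)\cdot\nabla h(z)+O(\de).
\end{equation}
The error is deterministic, and uniform over bounded sets of test fields $\psi$. Lemma~\ref{lem:GD} then implies
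\begin{equation}\label{eq:moments}
\limsup_{c\searrow2}\|h^\de(\vp)\|_p\le C\sqrt p\,\|\vp\|_{-1}\qquad\text{for all }p\ge1 .
\end{equation}

\subsection{From the transfer matrices to the six-vertex model: proof of Theorem~\ref{thm:6V}}

\paragraph{Proof of item 2.} Let $z_1,\dots,z_k\in\bbR^2$ have increasing second coordinates. Take faces $(x_j,y_j)$ with $\de\cdot(x_j,y_j)\to z_j$. On the cylinder of circumference $N$, the expectation of $\prod_j\nabla_{\alpha_j}h(x_j,y_j)$ is
\[
f_\Om(L)^{y_1-y_k}\,\big\langle\Om,K^{(\alpha_1)}\,U^{x_2-x_1}V^{y_2-y_1}\,K^{(\alpha_2)}\cdots U^{x_k-x_{k-1}}V^{y_k-y_{k-1}}\,K^{(\alpha_k)}\Om\big\rangle .
\]
It differs from the expectation under $\bbP_c$ by $O(\ep)$, and $f_\Om(L)=1+O(\ep)$. Choose $\eta>0$ such that $3\eta$ is smaller than all the vertical gaps between the $z_j$. Place a factor $|V|^{\eta/\de}$ on each side of each $K^{(\alpha_j)}$, taking it from the neighbouring power of $V$ or from $\Om$. All the resulting factors converge, by Propositions~\ref{prop:calc} and~\ref{prop:current}. Thus
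\begin{equation}\label{eq:S}
\de^{-k}\,\bbE_c\Big[\prod_j\nabla_{\alpha_j}h(x_j,y_j)\Big]\longrightarrow S_\alpha(z):=\big\langle\Om,J_{\alpha_1}\mathcal T(z_2-z_1)J_{\alpha_2}\cdots\mathcal T(z_k-z_{k-1})J_{\alpha_k}\Om\big\rangle .
\end{equation}
The approximating faces being arbitrary, the convergence is locally uniform.\qed

\paragraph{Proof of item 1.} By \eqref{eq:moments} and a diagonal argument, any sequence $c\searrow2$ has a subsequence along which $(h^\de(\vp))_{\vp\in\cD_0}$ converges, in finite-dimensional distributions and with all moments. The limit $\Phi$ is linear in $\vp$ and satisfies
\begin{equation}\label{eq:Phi}
\|\Phi(\vp)\|_p\le C\sqrt p\,\|\vp\|_{-1}.
\end{equation}
It is a random distribution modulo constants by Minlos' theorem, and its law is determined by its moments. We must show that these do not depend on the subsequence.

Call a product $\prod_j\Phi(\dv\psi_j)$ \emph{ordered} if the $\psi_j$ are supported in disjoint closed horizontal strips. We number the strips from bottom to top. By \eqref{eq:parts} and \eqref{eq:S}, an ordered product satisfies
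\begin{equation}\label{eq:ordered}
\bbE\prod_{j=1}^k\Phi(\dv\psi_j)=(-1)^k\sum_\alpha\int S_\alpha(z)\prod_j\psi_j^{\alpha_j}(z_j)\,dz .
\end{equation}
It remains to approximate general products by ordered ones.

Let $\cD_1\subset\cD_0$ consist of the functions $\partial_x\psi$, with $\psi$ a smooth compactly supported function. For $\vp\in\cD_0$, let $\vp_K$ be the average of its horizontal translates by at most $K$. Then $\vp-\vp_K\in\cD_1$, and $\|\vp_K\|_{-1}\to0$ as $K\to\infty$. So $\cD_1$ is dense in $\cD_0$, and the approximation preserves support in a horizontal strip.

Let $\theta_a(y)=\theta(y/\eta-a)$, $a\in\bbZ$, be a smooth partition of unity, with $\theta$ supported in $[-1,1]$. Call $a\in\bbZ^k$ \emph{separated} if $|a_i-a_j|\ge3$ for $i\ne j$. For later use, let $\cL:=x\partial_y-y\partial_x$.

\begin{lemma}\label{lem:strips}
Let $\vp_1,\dots,\vp_k\in\cD_1$. As $\eta\to0$,
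\[
\sum_{a\text{ separated}}\ \prod_j\Phi(\theta_{a_j}\vp_j)\longrightarrow\prod_j\Phi(\vp_j)\qquad\text{in }L^2 .
\]
The same holds if, for one index $j$, the operator $\cL$ is applied to the test function on both sides.
\end{lemma}

\begin{proof}
If $\vp=\partial_x\psi$, the Fourier transform of $\theta_a\vp$ is at most $C\eta|p_1|(1+|p_1|)^{-2}$ in modulus. Therefore $\|\theta_a\vp\|_{-1}\le C\eta$. Since $\cL(\theta_a\vp)$ is the divergence of $\theta_a\vp\cdot(-y,x)$, we also have $\|\cL(\theta_a\vp)\|_{-1}\le C\eta^{1/2}$.

Expand $\prod_{i<j}(1-\mathbf 1_{|a_i-a_j|\le2})$ as a signed sum over graphs on $\{1,\dots,k\}$. For each graph, the sum over $a$ factorises over the connected components. An isolated vertex $j$ contributes $\Phi(\vp_j)$, or $\Phi(\cL\vp_j)$. A component with $m\ge2$ vertices contributes $O(1/\eta)$ non-zero terms. By \eqref{eq:Phi}, each of them is $O(\eta^{m-1/2})$ in every $L^p$. By H\"older's inequality, every graph with an edge contributes $O(\eta^{1/2})$.
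\end{proof}

Each term of the sum in the lemma is ordered, because $\theta_a\partial_x\psi=\partial_x(\theta_a\psi)$. Hence \eqref{eq:ordered} determines all the moments of $\Phi$. This proves Theorem~\ref{thm:6V}.\qed

\subsection{From the six-vertex to the random-cluster model: proof of Theorem~\ref{thm:RCM}}

We have to remove the bias $m:=\tanh\la$ of the signs $\tilde\sigma_\ell$, and to separate $\phi^0_q$ from $\phi^1_q$. We use the coupling of Proposition~\ref{prop:measure}, and write $X_\ell=X_\ell(\vp)$.

For $q>4$, each face is surrounded by finitely many loops, and we may set $h:=\sum_\ell\tilde\sigma_\ell\mathbf 1_{{\rm int}\,\ell}$. We need two facts about this function under $\phi^1_q$. First, $1-h$ has the law of the translate of $h$ by $e_1$ (\cite{GP}; see \cite[Theorem~1.1 and Proposition~2.1]{DA}). By duality, this translate has the law of $h$ under $\phi^0_q$. So $h$ and $1-h$ have the same law under the mixture. Second, for $k$ of the appropriate parity, the probability that $h(z)=k$ is proportional to $e^{-\la(k-1/2)^2}$ \cite[Theorem~1]{DA}.

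We have $\bbE[\tilde\sigma]=m$, $\bbE[e^{-2\la\tilde\sigma}]=1$ and $\bbE[\tilde\sigma e^{-2\la\tilde\sigma}]=-m$. Conditionally on the loops, $e^{-2\la h(z)}h^\de(\vp)$ thus has expectation $m\sum_\ell X_\ell\,(1-2\cdot\mathbf 1_{z\in{\rm int}\,\ell})$. Integrate in $z$ against $\vp$, and use the symmetry $h\mapsto1-h$:
\[
2m\,\bbE\sum_\ell X_\ell^2=-\bbE\big[(e^{-2\la h})^\de(\vp)\,h^\de(\vp)\big]=e^{-\la}\,\bbE\big[\big(\sinh(2\la h-\la)\big)^\de(\vp)\,h^\de(\vp)\big].
\]
By the second fact, $\sinh(2\la h(z)-\la)-(2\la h(z)-\la)$ is $O(\la^{3/2})$ in $L^2$. Together with \eqref{eq:moments}, this gives $\bbE\sum_\ell X_\ell^2=\bbE[h^\de(\vp)^2]+o(1)$. On the other hand,
\[
\bbE[h^\de(\vp)^2]=(1-m^2)\,\bbE\sum_\ell X_\ell^2+\bbE\Big[\Big(m\sum_\ell X_\ell\Big)^2\Big].
\]
Therefore $m\sum_\ell X_\ell\to0$ in $L^2$.

Couple the signs so that $\tilde\sigma_\ell\ge\sigma_\ell$. The differences are independent, with mean $m$ and variance at most $2m$. It follows that $h^\de(\vp)-\sum_\ell\sigma_\ell X_\ell\to0$ in $L^2$ under the mixture, and hence under each $\phi^i_q$.

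Finally, $h^\de(\vp)$ under $\phi^0_q$ has the law of $h^\de(\vp(\cdot-\de e_1))$ under $\phi^1_q$. By \eqref{eq:parts} and Lemma~\ref{lem:GD}, this translation changes $h^\de(\vp)$ by $o(1)$ in $L^2$. So the laws and second moments of $h^\de(\vp)$ under $\phi_q^0$ and $\phi^1_q$ are asymptotically equal. Their averages converge by Theorem~\ref{thm:6V}, and both items follow.\qed

\subsection{The limiting field: proof of Theorem~\ref{thm:field}}

The field $\Phi$ is centred. It inherits from $\bbP_c$ invariance under translations and under the symmetries of the square.

\subsubsection{Reflection positivity, mass gap and rotations}

Let $\Theta$ be the reflection in the horizontal axis. For an ordered product $F=\prod_j\Phi(\dv\psi_j)$ supported in $\{y>0\}$, define
\[
\Psi(F):=(-1)^k\sum_\alpha\int\mathcal T(z_1)J_{\alpha_1}\mathcal T(z_2-z_1)\cdots J_{\alpha_k}\Om\ \prod_j\psi_j^{\alpha_j}(z_j)\,dz\ \in\cH .
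\]
Let $F'_d$ be the translate by $(0,d)$ of another such product $F'$. Since $J_1$ is symmetric and $J_2$ is antisymmetric, \eqref{eq:ordered} gives
\[
\bbE[\Theta F\cdot F'_d]=\langle\Psi(F),e^{-dH}\Psi(F')\rangle,\qquad\bbE[F]=\langle\Om,\Psi(F)\rangle .
\]
This extends to linear combinations. For $d=0$ it shows that $0\le\bbE[\Theta F\cdot F]=\|\Psi(F)\|^2\le\|F\|_2^2$. Proposition~\ref{prop:calc}(iii) then gives $|{\rm Cov}(\Theta F,F'_d)|\le e^{-d}\|F\|_2\|F'\|_2$. By Lemma~\ref{lem:strips} and the density of $\cD_1$, both inequalities extend to all polynomials in the field in the upper half-plane. This proves reflection positivity and item 2 for horizontal lines, and by symmetry for vertical ones. The other directions will follow from rotational invariance.

For $\epsilon\in\{\pm1\}^k$, consider
\[
S_\epsilon(w,w'):=\big\langle\Om,J_{\epsilon_1}e^{-w_1P_+-w'_1P_-}J_{\epsilon_2}\cdots e^{-w_{k-1}P_+-w'_{k-1}P_-}J_{\epsilon_k}\Om\big\rangle .
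\]
By Proposition~\ref{prop:current}, it is analytic when all $w_j,w_j'$ have positive real part. Conjugating by $\mathcal U_\tau$ and using \eqref{eq:boost},
\[
S_\epsilon(w,w')=e^{-\tau\sum_j\epsilon_j}\,S_\epsilon(e^{-\tau}w,e^\tau w').
\]
The identity extends analytically to small imaginary $\tau$. In \eqref{eq:ordered}, $J_+$ and $J_-$ represent the derivatives of $\Phi$ in $y+ix$ and $y-ix$. For $w'=\bar w$ and imaginary $\tau$, the identity therefore says that the expectation of an ordered product is unchanged by a small rotation. Differentiate in the angle and apply Lemma~\ref{lem:strips}. We find that
\[
I(\vp_1,\dots,\vp_k):=\sum_i\bbE\Big[\Phi(\cL\vp_i)\prod_{j\ne i}\Phi(\vp_j)\Big]
\]
vanishes on $\cD_1^k$.

Let $\vp\in\cD_0$, and let $\vp^K$ be its translate by $(K,0)$. Then $\vp-\vp^K\in\cD_1$ and $\|\cL\vp^K\|_{-1}=O(K)$. Item 2 for vertical lines gives $I(\vp^K,\vp_2,\dots,\vp_k)=O(Ke^{-K})$, for any $\vp_2,\dots,\vp_k\in\cD_0$. We may thus replace $\cD_1$ by $\cD_0$ in one variable after another, and $I$ vanishes on $\cD_0^k$. All the moments of $\Phi$ are therefore invariant under rotations. Items 1 and 2 are proved.

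\subsubsection{The two-point function}

\paragraph{Proof of \eqref{eq:KL}.} Let $Q$ be the spectral measure on $\cG$ of the vector $Z_0\Om$, and put $\nu:=(1-f(0))^{-2}Q$. By $SU(2)$ invariance of $D_1$, the vectors $Z_t\Om$ are orthogonal to $\Om$. So $Q$ and $\nu$ are carried by $\cG\setminus\{1\}$. Applying \eqref{eq:comm} to $\Om$ gives $(1-T_0)Z_t\Om=(1-T_t)Z_0\Om$. Hence $Z_t\Om$ has spectral measure $|1-f(t)|^2\nu$, and
\begin{equation}\label{eq:Gnu}
G\big(\tfrac i\pi(t-s)\big)=\langle\Om,Z_sZ_t\Om\rangle=-\int(1-f(s))(1-f(t))\,d\nu .
\end{equation}
Since $Z_\tau\Om=\mathcal U_\tau Z_0\Om$, the measure $\nu$ is invariant under translations of $f$. We may write it as $\nu_0\otimes d\tau$, where $\nu_0$ is a measure on translation classes and $P_\pm=\frac\mu2e^{\pm\tau}$. Let $n(f):=\int_\bbR(1-f)^2$. For every translation-invariant function $F\ge0$,
\begin{equation}\label{eq:palm}
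\int F\,d\nu_0=\int\frac Fn\,dQ .
\end{equation}
As $n\ge1/C$ on $\cG\setminus\{1\}$, the measure $\nu_0$ is finite. Let $\rho$ be the image of $4\pi\nu_0$ under $\mu$. It is carried by $[1,\infty)$.

We have $K_t\Om=\frac12(T_t^{-1}-T_t)(1-T_0)^{-1}Z_0\Om$, and $\frac12e^{\pm t}(f(t)^{-1}-f(t))\to8P_\pm$ as $\Re t\to\pm\infty$. Letting $r\to\infty$ in \eqref{eq:J} gives $J_\pm\Om=P_\pm(1-T_0)^{-1}Z_0\Om$, when tested against vectors of bounded energy. For $z=(x,y)$ with $y>0$, it follows that
\[
S_{11}(0,z)=-\partial_x^2\int d\nu_0\int_\bbR e^{-\mu(y\cosh\tau+ix\sinh\tau)}d\tau=-\partial_x^2\int\frac{\mathrm K_0(\mu|z|)}{2\pi}\,\rho(d\mu),
\]
where $\mathrm K_0$ is the modified Bessel function. The last integrand is the Green function of $-\Delta+\mu^2$. So the bilinear forms given by the two sides of \eqref{eq:KL} agree on pairs of functions of $\cD_1$ supported in disjoint strips. Both forms are bounded for $\|\cdot\|_{-1}$. The argument of Lemma~\ref{lem:strips} and the density of $\cD_1$ show that they agree everywhere.

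\paragraph{Elementary bounds.} Let $f\in\cG\setminus\{1\}$ and $A(f):=\{t\in\bbR:f(t)\le\frac12\}$. This compact set contains the zeros of $f$. Each of its points is the centre of an interval of length $1/C$ on which $f\le\frac34$. The function $g(x):=-\log\tanh(x/2)$ satisfies $g(x)\ge2e^{-x}$ and $g'\le-g$. At a boundary point $a$ of $A(f)$, we thus have $\sum_je^{-|a-t_j|}\le\frac12$. Hence
\begin{equation}\label{eq:diam}
\mu\le\exp(\tfrac12{\rm diam}\,A(f)).
\end{equation}
We also use $|1-\prod_ja_j|\le\sum_j|1-a_j|$, valid for $|a_j|\le1$. For $t\in\bbR$ and $|\theta|\le\frac\pi4$, it gives
\begin{gather}
|1-f(t+i\theta)|\le Ce^{-{\rm dist}(t,A(f))}\le C\int_\bbR e^{-|t-s|}(1-f(s))^2ds,\label{eq:local}\\
(1-f(0))(1-f(t))\le8P_-\cdot8P_+e^{-t}=16\mu^2e^{-t}.\label{eq:mu}
\end{gather}
Finally, iterating Lemma~\ref{lem:tight} shows that, for $t_0=0$ and real $t_1,\dots,t_k$,
\begin{equation}\label{eq:tree}
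\int\prod_{i=1}^k(1-f(t_i))^2\,dQ=\Big\|\prod_{i=1}^k(1-T_{t_i})Z_0\Om\Big\|^2\le C_k\prod_{i=1}^k\sum_{j<i}\frac1{1+|t_i-t_j|^2}.
\end{equation}
In particular, $G_2(t):=\int(1-f(0))^2(1-f(t))^2d\nu\le C/(1+t^2)$.

\paragraph{Upper bound in \eqref{eq:AF}.} If $\mu\ge e^R$, then \eqref{eq:diam} implies $\iint_{t-s\ge2R}(1-f(s))^2(1-f(t))^2\,ds\,dt\ge1/C$. Integrating against $\nu_0$ gives $\nu_0[\mu\ge e^R]\le C\int_{2R}^\infty G_2\le C/R$.

\paragraph{Lower bound in \eqref{eq:AF}.} Let $t\ge1$ and $w=-\frac12+\frac{it}\pi$. By \eqref{eq:G}, $|G(w)|+|G(w+1)|\ge1/(Ct^2)$. Express both values by \eqref{eq:Gnu}, at the points $\mp\frac{i\pi}4$ and $t\pm\frac{i\pi}4$, and apply \eqref{eq:local}. We get
\[
\frac1{t^2}\le C\int_\bbR(1+|t-s|)e^{-|t-s|}\,G_2(s)\,ds .
\]
Put $Y(f):=\int_R^{4R}(1-f)^2$. Integrating over $t\in[2R,3R]$ yields $\int Y\,dQ=\int_R^{4R}G_2\ge1/(CR)$ for $R$ large. By \eqref{eq:mu} and \eqref{eq:Gnu}, the set $\{\mu<e^{R/4}\}$ contributes only $O(e^{-R/2})$ to this integral. On the other hand, $\int Y^2n\,dQ\le\int Yn^2\,dQ\le C/R$ by \eqref{eq:tree} with $k=3$. The Cauchy--Schwarz inequality and \eqref{eq:palm} give
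\[
\frac1{CR^2}\le\Big(\int Y\mathbf 1_{\mu\ge e^{R/4}}\,dQ\Big)^2\le\nu_0[\mu\ge e^{R/4}]\int Y^2n\,dQ\le\frac CR\,\nu_0[\mu\ge e^{R/4}],
\]
as required.

\paragraph{The total mass.} This is the only place where we use \cite{DKLM}. By the main theorem there, the correlations of height increments under $\bbP_2$ converge to those of the field with covariance $-\frac2\pi\cdot\frac1{2\pi}\log|z-z'|$. With $h_j:=h(0,j)$, this gives
\[
\bbE_2[(h_k-h_0)(h_{3k}-h_{2k})]\longrightarrow-\frac1{\pi^2}\log\frac43\qquad\text{as }k\to\infty .
\]
Proposition~\ref{prop:qKZ} gives the same limit for $\vartheta_\la=0$ as in the window, and $\bbP_c\to\bbP_2$. Hence, for $i<j$,
\[
\bbE_2[(h_i-h_{i-1})(h_j-h_{j-1})]=\langle\Om,Z_0T_0^{\,j-i-1}Z_0\Om\rangle=-\int f(0)^{j-i-1}dQ .
\]
Summing over $i$ and $j$,
\[
\bbE_2[(h_k-h_0)(h_{3k}-h_{2k})]=-\int I_k\,d\nu_0,\qquad I_k(f):=\int_\bbR(1-f(t)^k)^2f(t)^k\,dt .
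\]
As $t\to\pm\infty$, $-\log f(t)\sim8P_\pm e^{\mp t}$. Therefore $I_k(f)\to2\int_0^\infty(1-e^{-s})^2e^{-s}\,ds/s=2\log\frac43$.

Let us check domination. On a component of $\bbR\setminus A(f)$, write $-\log f=g_1+g_2$, separating the zeros on the left from those on the right. The integrand is at most $C\sum_{i}\min\{kg_i,1/(kg_i)\}$, and each $g_i$ is monotone with $|g_i'|\ge g_i$. The component thus contributes at most $C\min\{1,\text{its length}\}$. So $|I_k(f)|$ is at most $C$ times the length of the $1$-neighbourhood of $A(f)$, and hence at most $Cn(f)$. This is $\nu_0$-integrable by \eqref{eq:palm}. We conclude that $\nu_0$ has mass $1/(2\pi^2)$, and that $\rho$ has mass $2/\pi$. Item 3 is proved.

\subsubsection{The field is not Gaussian}

The reason is that a large loop shifts the height in its interior at a cost proportional to its perimeter. For a massive Gaussian field, the cost would be proportional to the area.

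Let $B_n$ be the ball of radius $n$, and $\mathcal C_n$ the event that $B_n$ is connected to $\partial B_{2n}$. We use the theorem of K\"ohler-Schindler and Tassion \cite{KST}: for a positively associated percolation measure with the symmetries of the square lattice, the probability of crossing a rectangle in the long direction is bounded below by a positive function of the probability in the short direction, and this function depends only on the aspect ratio. With the FKG inequality, it has the following consequence. If $\phi_q^0[\mathcal C_n]\ge a>0$ and $n$ is large, then for all $K\ge1$,
\begin{equation}\label{eq:circuit}
\phi^0_q[\text{an open circuit in $B_{2Kn}$ surrounds }B_{Kn}]\ge e^{-C(a)K}.
\end{equation}
By the FKG inequality, reflection symmetry and \eqref{eq:xi}, $\phi_q^0[0\leftrightarrow z]\le e^{-\|z\|_\infty/\xi}$. Letting $K\to\infty$ in \eqref{eq:circuit} therefore shows that $n\le C'(a)\xi$. In other words,
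\begin{equation}\label{eq:far}
\lim_{D\to\infty}\limsup_{q\searrow4}\phi_q^0[\mathcal C_{D\xi}]=0 .
\end{equation}

We claim that $\phi^0_q[\mathcal C_\xi]$ does not tend to $0$. Suppose that it does. By a covering argument, so does $\phi^0_q[\mathcal C_{2\xi}]$. With probability tending to $1$, a dual circuit in $B_{4\xi}$ then surrounds $B_{2\xi}$. Condition on the outermost such circuit and on everything outside of it. The law inside is a free measure. The standard monotone coupling of this measure with $\phi_q^0$, exploring from the outside, makes the two configurations agree inside a common dual circuit around $B_\xi$, except with probability $\phi^0_q[\mathcal C_\xi]$. By Theorem~\ref{thm:RCM}, $\Phi(\vp)$ and $\Phi(\vp')$ are then independent whenever $\vp$ is supported in $B_{1/2}$ and $\vp'$ outside $B_5$. This contradicts \eqref{eq:KL}, since $\rho\ne0$.

We may thus fix a sequence $q\searrow4$ along which \eqref{eq:circuit} holds with $n=\xi$ and a fixed constant. Let $\vp_0$ be a smooth probability density supported in $B_{1/2}$. For $D\ge2K$, let $\vp$ be $K^{-2}\vp_0(\cdot/K)$ minus its translate by $(4D,0)$. By \eqref{eq:far}, we can choose $D=D(K)$ so that, with probability at least $\frac12e^{-CK}$, the circuit in \eqref{eq:circuit} exists and $\mathcal C_{D\xi}$ fails. The outer boundary $\ell$ of the cluster of this circuit then has $X_\ell(\vp)=1$. Given all the other signs, one of the two values of $\sigma_\ell$ makes the absolute value of the field at least $1$. Passing to the limit,
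\[
\bbP[|\Phi(\vp)|\ge1]\ge\tfrac14e^{-CK}.
\]
But \eqref{eq:KL} gives $\bbE[\Phi(\vp)^2]\le\|\vp\|_{L^2}^2\le C/K^2$. If $\Phi$ were Gaussian, the probability above would be at most $2e^{-K^2/C}$. This fails for large $K$, and the proof of Theorem~\ref{thm:field} is complete.\qed

\section{Matrix computations}\label{sec:comp}

\paragraph{Properties of $\kappa$.} Clearly $\kappa(u)=\kappa(-1-u)=\kappa(u+i\pi/\la)$ and $\overline{\kappa(u)}=\kappa(\bar u)$. For $|\Re u|<1$, expanding the logarithms gives
\[
\log\big([1+u][1-u]\big)=2\la-2\log(2\sinh\la)-\sum_{k\ge1}\tfrac2ke^{-2k\la}\cosh(2k\la u).
\]
Since $\cosh(k\la(1+2u))+\cosh(k\la(1-2u))=2\cosh(k\la)\cosh(2k\la u)$, we deduce that
\begin{equation}\label{eq:kappa}
\kappa(u)\kappa(u-1)=\kappa(u)\kappa(-u)=[1+u][1-u].
\end{equation}
Similarly, $\log(\kappa(-\frac12)/[\frac12])=\frac\la2+\sum_{k\ge1}\frac{e^{-k\la}}k\big(1-\frac{e^{-k\la}}{\cosh(k\la)}\big)=\mathfrak f$.

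\paragraph{Proof of Lemma~\ref{lem:norm}(i).} Write $t_a$ for transposition in the space $a$. Using $1-[u]^2=[1+u][1-u]$, one checks that
\[
\sR(u)\sR(-u)=[1+u][1-u],\qquad\sR(u)^*=\sR(\bar u),\qquad\sR_{aj}(u)^{t_a}=-\sigma_a^y\sR_{aj}(-1-u)\sigma_a^y .
\]
The last two identities give the formula for the adjoint, $N$ being even. If $\Re u=0$, then $\sR(u)/\kappa(u)$ is unitary by \eqref{eq:kappa}, and so is $\sM_a(u)$. If $\Re u=-1$, then $\sR(u)^{t_a}/\kappa(u)$ is unitary. So is $\sM_a(u)^{t_a}$, which is the product of these factors in the reverse order. In both cases the entries of $\sM$ have norm at most $1$. Their norms are periodic, and the maximum principle applies.\qed

\paragraph{Proof of Lemma~\ref{lem:norm}(ii).} In the spaces $a,b$, consider the vectors
\[
v:=|{+-}\rangle-|{-+}\rangle,\qquad v_\pm:=|{\pm\pm}\rangle,\qquad v_0:=[2]^{-1/2}(|{+-}\rangle+|{-+}\rangle).
\]
We use the identities $[u+1][u-1]+1=[u]^2$ and $[u+1]+[u-1]=[2][u]$. Direct multiplication shows that $\sR_{aj}(u)\sR_{bj}(u-1)$ acts on $v\otimes\bbC^2$ as the scalar $[u+1][u-1]$. Together with \eqref{eq:kappa}, this identity and its transpose give the two statements about $\sP^-$.

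The product $\sR_{bj}(u-1)\sR_{aj}(u)$ preserves ${\rm span}(v_+,v_0,v_-)\otimes\bbC^2$. It acts there as $[u]\,\mathsf L(u)$, where $\mathsf L(u)$ is equal to
\[
[u+1]\ \text{ on }v_\pm\otimes|\pm\rangle,\qquad
\begin{pmatrix}[u-1]&\sqrt{[2]}\\\sqrt{[2]}&[u]\end{pmatrix}\ \text{ on }\big(v_\pm\otimes|\mp\rangle,\ v_0\otimes|\pm\rangle\big).
\]
Declare $v_+,v_0,v_-$ orthonormal, which changes norms by a bounded factor. Put $\tilde{\mathsf L}(u):=[u]\,\mathsf L(u)/([1+u][1-u])$. On the range of $\sP_{ab}^+$, the operator $\sM_b(u-1)\sM_a(u)$ is a product of $N$ copies of $\tilde{\mathsf L}(u)$.

If $\Re u=\frac12$, then $[u-1]=-\overline{[u]}$ and
\[
|[u]|^2+[2]=[u][1-u]+[2]=[1+u][2-u]=|[u+1]|^2 .
\]
So $\tilde{\mathsf L}(u)$ is unitary. The transpose of $\mathsf L(u)$ in the auxiliary space has the same form, with $[u+1]$ and $[u-1]$ exchanged. If $\Re u=-\frac12$, the same computation shows that this transpose of $\tilde{\mathsf L}(u)$ is unitary.

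The nine entries of the product thus have norm at most $1$ on both lines $\Re u=\pm\frac12$. They are analytic and bounded in between, and vanish to order $N$ at $u=0$. The function $\tan(\pi u/2)$ has modulus $1$ on these lines, and its only zero between them is $0$. The Phragm\'en--Lindel\"of principle, applied to the quotients by $\tan(\pi u/2)^N$, bounds the second term of \eqref{eq:fusion}.

For the first term, \eqref{eq:RTT} gives $\sR_{ab}(1)\sM_a(u)\sM_b(u-1)=\sM_b(u-1)\sM_a(u)\sR_{ab}(1)$. The matrix $\sR(1)$ vanishes on $v$, and has eigenvalues $2$ and $[2]$ on the range of $\sP^+$. The bound follows.\qed

\paragraph{Proof of \eqref{eq:G}.} Take $n=2$ and $w=u-1-u_1$ in \eqref{eq:E1}. Write $D_b(u-1)=x+y\sP_{1b}$, with $x=\frac14(1-G(w))$ and $y=\frac12G(w)$. Then
\[
(w^2-1)\,D_a(u)=\tr_b\big[(\alpha+\beta\sP_{1b})(1-\sP_{ab})(w+\sP_{1b})\big],\qquad\alpha:=wx-y,\quad\beta:=wy-x .
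\]
Multiply by $\sP_{1a}$ and take the full trace. On $(\bbC^2)^{\otimes3}$, the identity, a transposition and a $3$-cycle have traces $8$, $4$ and $2$. We obtain
\[
(w^2-1)\big(\tfrac12+\tfrac32G(w+1)\big)=2\alpha(w-1)-2\beta(w+2)=\tfrac12(w^2+2)-\tfrac32w(w+2)G(w),
\]
which is \eqref{eq:G}. It agrees with the equation for the two-site function in \cite{BJMST}.\qed

\end{document}
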